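\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]

\newcommand{\RR}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\FF}{{\bf F}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\Tor}{{\rm Tor}\,}
\newcommand{\II}{{\rm II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.}

\title{\bf The Homology of a Complete Manifold\\ with Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{Abstract}
\end{center}
In each dimension $n\ge 11$ we determine the possible homology groups of a complete manifold with positive Ricci curvature which is the interior of a compact simply connected manifold with simply connected boundary. They are exactly the groups which occur with no curvature assumption. We also prove a restriction on the codimension two homology under nonnegative Ricci curvature. It shows that, when the boundary is arbitrary, the same description is correct up to a bounded number of generators. The examples come from a surgery along submanifolds whose geometry is unrestricted. This surgery also produces closed manifolds with positive Ricci curvature and any prescribed simply connected finite homotopy type below the middle dimension.

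\section{Introduction}

Positive Ricci curvature kills the codimension one homology of a complete noncompact manifold. Here we describe its effect in the remaining degrees, for simply connected manifolds of finite topological type and dimension at least $11$. Every list of homology groups which is topologically possible with a simply connected end does occur (Thm~\ref{A}). Allowing other ends gains only a bounded number of generators, in codimensions two and three (Thm~\ref{B} and Cor~\ref{Cor1}). The examples come from a general construction (Thm~\ref{C}) which also applies to closed manifolds (Cors~\ref{Cor2} and~\ref{Cor3}).

The vanishing of $H_{n-1}(M,\RR)$ for a complete noncompact $M^n$ with $\Ric>0$ is a 1976 theorem of Yau [Yau]. The integer version was obtained by Shen when the Busemann function is proper [Sh], by Itokawa and Kobayashi when the volume growth is faster than linear [ItKo], and by Shen and Sormani in general [ShSo]. The last paper also shows that $H_{n-2}(M,\ZZ)$ is torsion free if $M$ is orientable. In degree one there are restrictions coming from the fundamental group [KaWi], although $H_1$ need not be finitely generated [BNS], [WuYa].

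In the other direction, Sha and Yang showed that the Betti numbers of manifolds with $\Ric>0$ are not bounded in terms of the dimension [ShYa1], [ShYa2]. Further examples were built by gluing and surgery [Pe], [Wr], [Bu], [Re], and examples with torsion by Sasakian geometry [BoGa]. The surgery theorems require a special metric, essentially a round product, near the sphere being removed. They therefore lead to particular families, such as connected sums of sphere bundles and boundaries of plumbings. To our knowledge it has remained open which homology groups occur in a given high dimension.

All manifolds below are smooth, and coefficients are integers unless stated otherwise. Simply connected spaces are nonempty and connected. We write $\Tor G$ for the torsion subgroup of $G$.

\begin{Thm}\label{A}
Let $n\ge 11$ and let $G_2,\dots,G_n$ be finitely generated abelian groups. The following are equivalent.

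\smallskip
(i) There is a compact simply connected manifold $W^n$, with simply connected boundary and $H_j(W)\cong G_j$ for $2\le j\le n$, whose interior has a complete metric with $\Ric>0$.

(ii) There is such a manifold $W^n$, with no condition on the metric.

(iii) $G_n=G_{n-1}=0$, the group $G_{n-2}$ is free, and $G_{n-2}\oplus \Tor G_{n-3}$ is a quotient of $G_2$.
\smallskip

The metric in (i) can be chosen with linear volume growth or with Euclidean volume growth.
\end{Thm}

In particular $G_2,\dots,G_{n-4}$ and the rank of $G_{n-3}$ can be prescribed freely. The last condition in (iii) comes from the simple connectivity of the boundary. The next theorem shows that curvature forces an approximate form of it, with no assumption on the end or on the topological type.

\begin{Thm}\label{B}
There is a constant $C(n)$ with the following property. Let $M^n$ be a complete noncompact manifold with $\Ric\ge0$ and let $\FF$ be a field. Assume that $M$ is orientable or that $\FF=\ZZ_2$. Then the kernel of
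$$
H_{n-2}(M,\FF)\cong H^2_c(M,\FF)\longrightarrow H^2(M,\FF)
$$
has dimension at most $C(n)$. Consequently
$$
\dim H_{n-2}(M,\FF)\le \dim H_2(M,\FF)+C(n).
$$
\end{Thm}

The product $S^{n-2}\times\RR^2$, $n\ge5$, shows that $C(n)$ cannot be zero. Theorem~\ref{B} is a short consequence of the Margulis lemma of Kapovitch and Wilking [KaWi]. Most of our work goes into the following existence theorem.

\begin{Thm}\label{C}
Let $n\ge9$, let $K$ be a compact polyhedron in the disc $D^{n-2}$, and let $L=K\cap S^{n-3}$. Suppose that $K$ and $L$ are simply connected, $\dim K\le n-5$ and $\dim L\le n-6$. Then there is a compact simply connected manifold $W^n$ such that:

\smallskip
(i) the interior of $W$ has complete metrics with $\Ric>0$, one with linear and one with Euclidean volume growth;

(ii) $\partial W$ is the boundary of a regular neighborhood of $L$ in $S^n$, is simply connected, and has a metric with $\Ric>0$;

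(iii) $H_j(W)\cong H_j(K)\oplus H^{n-j}(K,L)$ for every $j$.
\end{Thm}

The following diagram outlines the proofs of Theorems~\ref{A} and~\ref{C}.
{\small
$$
\begin{array}{ccccc}
\fbox{\shortstack{groups\\ $G_j$}}
&\xrightarrow{\text{Prop \ref{Alg}}}&
\fbox{\shortstack{polyhedra\\ $L\subset K$}}
&\xrightarrow{\text{Prop \ref{Drill}}}&
\fbox{\shortstack{$X$, a sphere with\\ discs drilled out}}\\[3ex]
&&&&\Big\downarrow{\scriptstyle\text{Prop \ref{Neck}}}\\[2ex]
\fbox{\shortstack{complete metric\\ with $\Ric>0$}}
&\xleftarrow{\text{Prop \ref{Close}}}&
\fbox{\shortstack{$\partial(X\times D^3)$\\ has $\Ric>0$}}
&\xleftarrow{\text{Prop \ref{Close}}}&
\fbox{\shortstack{$X$ is convex with positive\\ weighted Ricci curvature}}
\end{array}
$$
}

\begin{Cor}\label{Cor1}
Let $W^n$, $n\ge 4$, be a compact simply connected manifold with nonempty boundary, whose interior has a complete metric with $\Ric>0$. Put $G_j=H_j(W)$. Then $G_n=G_{n-1}=0$, the group $G_{n-2}$ is free, and there is a homomorphism $G_2\to G_{n-2}\oplus\Tor G_{n-3}$ whose cokernel is generated by $C(n)$ elements.
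\end{Cor}

\begin{Cor}\label{Cor2}
Let $P$ be a simply connected finite complex of dimension $d\ge2$, and let $n\ge\max(2d+4,9)$. Then $P$ is a homotopy retract of a closed manifold $\Sigma^{n-1}$ with $\Ric>0$ such that $\pi_j(\Sigma)\cong\pi_j(P)$ for $j\le n-d-2$. Moreover $\Sigma$ bounds a manifold homotopy equivalent to $P$ whose interior has a complete metric with $\Ric>0$.
\end{Cor}

\begin{Cor}\label{Cor3}
Let $N$ be a closed simply connected manifold of dimension $k\ge10$. Then $N\#N$ has the homology of a closed simply connected $k$-manifold with $\Ric>0$. If $k\equiv2 \pmod 4$, so does $N$.
\end{Cor}

Note that we do not decide which diffeomorphism types carry positive Ricci curvature. Theorem~\ref{A} also leaves open the dimensions below $11$ and the realization of infinitely generated groups, and our $C(n)$ is not sharp.

The construction rests on earlier ideas. Warping a small sphere over a base, and filling it in along necks around \emph{points}, is the surgery of Sha and Yang [ShYa2]. Hupp, Naber and Wang used a small warped $S^2$ to make room for gluings at arbitrary points [HNW]. We record such a sphere by a Bakry--\'Emery weight as in [Lo]. Weighted surgery near round spheres was studied by Reiser and Tripaldi [ReTr], and a simultaneous change of conformal factor and weight is used in [CMT]. What is new here is a neck around a submanifold of any dimension and any intrinsic geometry, which may end on the necks already built. It can therefore be repeated for every cell of a complex without raising the dimension.

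Two sections follow. Section 2 uses only duality and handle theory: it defines $W$, computes its homology, and presents its base as a sphere with discs drilled out [Props~\ref{Drill}--\ref{Alg}]. Section 3 constructs the metrics [Props~\ref{Glue}--\ref{Close}], and ends with the proofs of Theorem~\ref{B} and the corollaries.

\section{Topology and $H_*(M,\ZZ)$}

Our open manifolds will be halves of closed manifolds, so we keep track of a reflection. Corners are rounded whenever they appear.

\begin{Def}\label{Mirror}{\em
A {\em manifold with a mirror} is a compact manifold $X^m$, possibly with boundary, with a smooth involution $\iota$ whose fixed set $X_0$ is a hypersurface transverse to $\partial X$. We call $X_0$ the {\em mirror}.

Let $Y\subset X$ be a compact invariant submanifold of codimension $q\ge3$ which meets $\partial X$ transversally in $\partial Y=Y\cap\partial X$. Suppose that $Y$ has a tubular neighborhood $Y\times D^q$ on which $\iota(y,z)=(\iota y,z)$. To {\em drill} $X$ along $Y$ is to remove $Y\times{\rm int}\,D^q$. The result is again a manifold with a mirror.}
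\end{Def}

Let $K$ and $L$ be as in Theorem~\ref{C} and put $m=n-2\ge7$. Thus $\dim K\le m-3$ and $\dim L\le m-4$. After adding a collar to $D^m$, and the corresponding collar of $L$ to $K$, we may assume that $K$ is a product in a collar $S^{m-1}\times[0,2]$ of the boundary. The hypotheses are unchanged.

Let $X_+$ be a smooth regular neighborhood of $K$ in $D^m$ which meets the collar in $X_0\times[0,2]$, where $X_0$ is a regular neighborhood of $L$ in $S^{m-1}$. Then $\partial X_+=X_0\cup F$, where $F$ is the frontier of $X_+$ in $D^m$. Regard $D^m$ as a hemisphere of $S^m$ and let $\iota$ be the reflection in the equator. Then $X=X_+\cup\iota X_+$ is a manifold with mirror $X_0$. Define
\begin{equation}\label{defW}
W=(X_+\times S^2)\cup(F\times D^3),\qquad \Sigma=\partial W=\partial(X_0\times D^3).
\end{equation}
So $W$ is one half of the closed $n$-manifold $\partial(X\times D^3)$, and $\Sigma$ is the mirror of that manifold. Note that $X_0\times D^3$ is a regular neighborhood of $L$ in $S^n$.

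\begin{Prop}\label{Drill}
The manifold $X$ is obtained from $S^m$ by finitely many drillings.
\end{Prop}

\noindent{\bf Proof:}
We use the following case of the handle cancellation theorems of Smale and Wall ([Sm], [Wa, Thm 3]). If $N$ is compact of dimension at least $6$, both $N$ and $\partial N$ are simply connected, and $H_j(N,\partial N)=0$ for $j\le2$, then $N$ is a handlebody with handles of index at most $\dim N-3$.

Let $N$ and $N_0$ be the closures of $D^m\setminus X_+$ and $S^{m-1}\setminus X_0$. The spaces $N$, $F$, $N_0$ and $\partial X_0$ are homotopy equivalent to $D^m\setminus K$, $X_+\setminus K$, $S^{m-1}\setminus L$ and $X_0\setminus L$ respectively. The removed polyhedra have codimension at least three, so all four spaces are simply connected by general position. By van Kampen's theorem so is $\partial N=F\cup N_0$. For $j\le2$, excision and duality give
\begin{align*}
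H_j(N_0,\partial N_0)&\cong H_j(S^{m-1},X_0)=0,\\
H_j(N,\partial N)&\cong H^{m-j}(N)\cong H^{m-j+1}(X_+,F)\cong H_{j-1}(K,L)=0 .
\end{align*}
Hence $N$ is a handlebody with handles of index at most $m-3$, and $N_0$ is one with handles of index at most $m-4$.

Let $N'$ be $N$ with the collar $N_0\times[0,1)$ deleted. It is a copy of $N$ in the open hemisphere, and the closure of $S^m\setminus X$ is
$$
N'\cup\iota N'\cup(N_0\times[-1,1]).
$$
First remove the handles of $N'$ in order, each together with its mirror image. Then remove $h\times[-1,1]$ for the handles $h$ of $N_0$, again in order. Each step is a drilling along a pair of core discs, or along $({\rm core}\ h)\times[-1,1]$. These discs have dimension at most $m-3$.
\qed

\begin{Prop}\label{Hom}
The manifolds $W$ and $\Sigma$ are simply connected, and
$$
H_j(W)\cong H_j(K)\oplus H^{n-j}(K,L),\qquad
H_j(\Sigma)\cong H_j(L)\oplus H^{n-1-j}(L).
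$$
The projections to the first summands are induced by homotopy retractions $W\to K$ and $\Sigma\to L$.
\end{Prop}

\noindent{\bf Proof:}
The two pieces of $W$ in (\ref{defW}) are simply connected and their intersection is connected, so $W$ is simply connected. Let $V=X_+\times D^3$. It is an orientable $(n+1)$-manifold whose boundary is the union of $W$ and $X_0\times D^3$. The inclusion $W\to V\simeq K$ has a right homotopy inverse, given by $X_+\times\{e\}\subset W$ for a point $e\in S^2$. Therefore
$$
H_j(W)\cong H_j(V)\oplus H_{j+1}(V,W).
$$
By Poincar\'e--Lefschetz duality the second summand is
$$
H^{n-j}(V,X_0\times D^3)\cong H^{n-j}(K,L).
$$
The same argument with $X_0\times D^3$ in place of $V$ applies to $\Sigma$.
\qed

\begin{Prop}\label{Alg}
In Theorem~\ref{A}, (ii) implies (iii). If (iii) holds, there is a pair $(K,L)$ as in Theorem~\ref{C} with $H_j(K)\oplus H^{n-j}(K,L)\cong G_j$ for $2\le j\le n$.
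\end{Prop}

\noindent{\bf Proof:}
Assume (ii). Then $H_0(W,\partial W)=H_1(W,\partial W)=0$. By duality $G_n=G_{n-1}=0$, and $G_{n-2}\cong{\rm Hom}(H_2(W,\partial W),\ZZ)$ is free. Since $H_1(\partial W)=0$, the map
\begin{equation}\label{onto}
G_2=H_2(W)\longrightarrow H_2(W,\partial W)\cong H^{n-2}(W)\cong G_{n-2}\oplus\Tor G_{n-3}
\end{equation}
is onto. This is (iii).

Now assume (iii), so that $m=n-2\ge9$. For $j\ge2$ let $P(G,j)$ be a Moore space, whose only reduced homology is $G$ in degree $j$. We take it to be a wedge of $j$-spheres and of $(j-1)$-fold suspensions of $2$-complexes $S^1\cup_pD^2$. Such a $2$-complex embeds in $S^5$. By suspension, a Moore space of dimension at most $i$ embeds in $S^{i+3}$. We use three kinds of pairs.

\smallskip
(a) For $3\le j\le n-7$, take $K=L=P(G_j,j)\subset S^{m-1}$. Here $\dim L\le j+1\le m-4$. This pair contributes $G_j$ in degree $j$ and nothing else in positive degrees.

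\smallskip
(b) For $j=n-6,\,n-5,\,n-4$ let $G=G_j$, and for $j=n-3$ let $G=G_j/\Tor G_j$. Put $i=n-1-j\in\{5,4,3,2\}$. Take
$$
L=P(G/\Tor G,\,i)\vee P(\Tor G,\,i-1)\subset S^{m-1},
$$
omitting the second factor when $i=2$, and let $K$ be the cone on $L$. Then $\dim L\le 5\le m-4$. The group $H^{n-j}(K,L)\cong H^i(L)\cong G$ is the only contribution in positive degrees.

\smallskip
(c) Put $Q=G_{n-2}\oplus\Tor G_{n-3}$, and let $A$ be the kernel of a surjection $G_2\to Q$. Take $L=P(A,2)$. Let $K$ be the mapping cylinder of a simplicial map $L\to P(G_2,2)$ inducing the inclusion $A\subset G_2$. As $\dim K\le4$, $\dim L\le3$ and $m\ge9$, general position embeds $K$ in $D^m$ with $K\cap S^{m-1}=L$. The only relative homology is $H_2(K,L)\cong Q$. Hence this pair contributes $G_2$ in degree $2$, ${\rm Hom}(Q,\ZZ)\cong G_{n-2}$ in degree $n-2$, and ${\rm Ext}(Q,\ZZ)\cong\Tor G_{n-3}$ in degree $n-3$.

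\smallskip
Place these pairs in disjoint half balls along $S^{m-1}$, and join their boundary parts by a tree of arcs in $S^{m-1}$. The result is homotopy equivalent to their wedge, so it is the required pair.
\qed

\section{Ricci Curvature and $H_*(M,\ZZ)$}

Second fundamental forms are taken with respect to the outward unit normal $\nu$, and are positive for a Euclidean ball. Under the change $g\mapsto e^{2u}g$ on a $k$-manifold, a principal curvature $\kappa$ becomes $e^{-u}(\kappa+\partial_\nu u)$, and the Ricci tensor becomes
\begin{equation}\label{conf}
\Ric-(k-2)\Hess u-(\Delta u)g+(k-2)(du^2-|du|^2g).
\end{equation}
For a function $\varphi$, put $f=e^{-\varphi/2}$ and
$$
\Ric^\varphi=\Ric+\Hess\varphi-\tfrac12d\varphi^2=\Ric-2\,\frac{\Hess f}{f}.
$$
This is the horizontal part of the Ricci tensor of $g+f^2g_{S^2}$.

\begin{Def}{\em
A manifold $X$ with a mirror is {\em positive} if it has an invariant metric $g$ and an invariant function $\varphi$ such that $\Ric^\varphi>0$ on $X$, $\Ric^\varphi>0$ for the induced metric and function on $X_0$, and $\partial X$ is strictly convex.}
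\end{Def}

No boundary condition is imposed on $\varphi$. The mirror is totally geodesic and orthogonal to $\partial X$, so $\partial X_0$ is strictly convex in $X_0$. The round sphere $S^m$, $m\ge3$, with $\varphi=0$ is positive.

We need three propositions. The first is Perelman's gluing theorem [Pe] (see also [ReWr]). We include a proof because we must control the mirror too.

\begin{Prop}\label{Glue}
Let two manifolds with $\Ric>0$ be glued by an isometry of their compact boundaries, and suppose that $\II_-+\II_+>0$. Then the metric can be smoothed near the seam so that $\Ric>0$. Suppose in addition that the pieces have isometric involutions which agree on the seam, and whose fixed sets are hypersurfaces with $\Ric>0$ transverse to it. Then the smoothing can be made invariant, with $\Ric>0$ on the fixed hypersurface.
\end{Prop}

\begin{Prop}\label{Neck}
A manifold obtained by drilling a positive manifold is positive.
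\end{Prop}

\begin{Prop}\label{Close}
If $X$ is positive, then $\partial(X\times D^3)$ has an invariant metric with $\Ric>0$ whose restriction to the mirror $\Sigma$ has $\Ric>0$. If $\Sigma$ cuts this manifold into halves $W$ and $\iota W$, then the interior of $W$ has complete metrics with $\Ric>0$, one with linear and one with Euclidean volume growth.
\end{Prop}

Propositions~\ref{Drill}, \ref{Hom}, \ref{Neck} and~\ref{Close} together give Theorem~\ref{C}. Theorem~\ref{C} and Proposition~\ref{Alg} give Theorem~\ref{A}, in which (i) trivially implies (ii).

\bigskip
\noindent{\bf Proof of Proposition~\ref{Glue}:}
Let $t$ be the signed distance from the seam. The two metrics are $dt^2+g^-_t$ for $t\le0$ and $dt^2+g^+_t$ for $t\ge0$. Extend both smoothly across $t=0$, invariantly if there are involutions. Then
$$
g_t^+=g_t^--t\,k_t,\qquad k_0=2(\II_-+\II_+)>0 .
$$
Fix a smooth function $\psi$ equal to $\max(t,0)$ for $|t|\ge1$, with $\psi''>0$ on $(-1,1)$. For $|t|\le\delta$ use the metric $dt^2+g_t$, where
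$$
g_t=g^-_t-\delta\,\psi(t/\delta)\,k_t .
$$
Put $\theta=\psi'(t/\delta)\in[0,1]$. Second $t$-derivatives enter the Ricci tensor only through $-\frac12\big(g_t''+({\rm tr}\,g_t'')dt^2\big)$. So for $|t|\le\delta$,
$$
\Ric=\frac{\psi''(t/\delta)}{2\delta}\big(k_t+({\rm tr}\,k_t)\,dt^2\big)+R(\theta)+O(\delta).
$$
Here $R(\theta)$ is a tensor along the seam, independent of $\delta$ and polynomial in $\theta$, and $R(0)$, $R(1)$ are the Ricci tensors of the two pieces.

Choose $\eta>0$ so that $R(\theta)>0$ for $\theta\in[0,\eta]\cup[1-\eta,1]$. For all other $\theta$, the number $\psi''(t/\delta)$ has a positive lower bound. Hence $\Ric>0$ when $\delta$ is small.

Geodesics normal to the seam which start in the fixed hypersurface stay in it. The induced metric there is therefore given by the same formula, and the same argument applies to it.
\qed

\bigskip
\noindent{\bf Proof of Proposition~\ref{Neck}:}
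Let $(X^m,g,\varphi)$ be positive, let $Y$ be as in Definition~\ref{Mirror}, and put $d=m-q$. Every choice below is made invariantly.

After an isotopy, $Y$ meets $\partial X$ orthogonally. Its normal bundle is then tangent to $\partial X$ along $\partial Y$. Orthonormalize the given framing of this bundle, and exponentiate with an auxiliary metric for which $\partial X$ is totally geodesic. This gives coordinates $(y,z)\in Y\times\{|z|\le\rho_0\}$ with $\iota(y,z)=(\iota y,z)$, in which $\partial X$ is $\{y\in\partial Y\}$ and the mirror is $\{y\in Y\cap X_0\}$. Along $Y$, the metric $g$ agrees with
$$
g_0=g_Y+|dz|^2 .
$$
Put $\rho=|z|$. Then $g-g_0=O(\rho)$, with bounded derivatives.

\medskip
\noindent{\em Step 1. Creating curvature of order $\rho^{-2}$ in every direction.}
Let $u$ be a function of $\rho$, and write $t=-\rho u'$ and $\dot t=\rho t'$. Set
$$
g_1=e^{2u}g,\qquad\varphi_1=\varphi+\mu u,\qquad\mu=m-\tfrac52 .
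$$
Let $k=m$ on $X$ and $k=m-1$ on $X_0$. By (\ref{conf}) and the conformal change of the Hessian,
\begin{equation}\label{wconf}
\Ric^{\varphi_1}(g_1)=\Ric^\varphi(g)-(\Delta u)g+(\mu-k+2)\Hess u+O(|du|+|du|^2).
\end{equation}
We chose $\mu$ so that $|\mu-k+2|=\frac12$ in both cases.

For $g_0$, the eigenvalues of $\rho^2\,\Hess u$ are $t-\dot t$ once, $-t$ with multiplicity $q-1$, and $0$. Thus $-\rho^2\Delta u=(q-2)t+\dot t$. Replacing $g_0$ by $g$ causes errors of size $O(\rho(|t|+|\dot t|))$ in these expressions. Suppose that $0<t\le\alpha$ and $|\dot t|\le t/10$. Since $q\ge3$, the terms added to $\Ric^\varphi(g)$ in (\ref{wconf}) are at least
\begin{equation}\label{gain}
\Big(\frac9{10}-\frac{11}{20}-C(\rho+\alpha)\Big)\frac t{\rho^2}\,g\ \ge\ \frac t{4\rho^2}\,g,
\end{equation}
provided $\rho_0$ and $\alpha$ are small. The same estimate holds when the background is flat space with $\varphi=0$.

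Along $\partial X$ we have $\partial_\nu\rho=O(\rho)$, so $\partial_\nu u=O(\alpha)$ wherever $0\le t\le\alpha$. Fix $\alpha$ so small that this is less than half the smallest principal curvature of $\partial X$. We also require that the numbers
$$
b=\frac\alpha{1-\alpha},\qquad\beta_0=\frac{\mu b}2
$$
satisfy $\beta_0\le\frac14$ and $bd\le\frac14$.

Choose a positive function $\tau(s)$ which equals $1$ for $s\le1$, decreases to $0$ as $s\to\infty$, and satisfies $|s\tau'|\le\tau/10$. Let $\chi_1(\rho)$ be a cutoff equal to $1$ for $\rho\le\rho_0/2$ and to $0$ near $\rho_0$. Define $u$ by
$$
t=\alpha\,\tau(\rho/\rho_1)\,\chi_1(\rho),\qquad u=0\ \mbox{ for }\rho\ge\rho_0 .
$$
Estimate (\ref{gain}) applies for $\rho\le\rho_0/2$. For $\rho\ge\rho_0/2$, the function $u$ tends to $0$ in $C^2$ as $\rho_1\to0$. So we may fix $\rho_1<\rho_0/2$ such that $\Ric^{\varphi_1}(g_1)>0$ on $X\setminus Y$ and on $X_0\setminus Y$. The boundary is still strictly convex. For $\rho\le\rho_1$ we have $e^u=c\rho^{-\alpha}$ with a constant $c$.

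\medskip
\noindent{\em Step 2. A model neck.}
Let $l$ stand for $d$ and, if $d\ge1$, also for $d-1$. On $\RR^l\times(\RR^q\setminus\{0\})$ consider the metric $\rho^{-2\alpha}(|dy|^2+|dz|^2)$ and the function $-\mu\alpha\log\rho$. This pair has positive weighted Ricci tensor by (\ref{gain}). With $r=\rho^{1-\alpha}/(1-\alpha)$ it takes the form
\begin{equation}\label{model}
\rho^{-2\alpha}|dy|^2+dr^2+w(r)^2g_{S^{q-1}},\qquad -2\log f(r),
\end{equation}
where $w=(1-\alpha)r$ and $f=\rho^{\mu\alpha/2}$. We will change $w$ and $f$ on $\{\rho<1\}$, keeping the weighted Ricci tensor positive for both values of $l$, so that some region $\{\rho\ge\rho_*\}$ has strictly convex boundary.

From now on a dot denotes $r\,d/dr$. Note that $\rho^{-\alpha}$ is a constant times $r^{-b}$. Put
$$
a=\frac{\dot w}w,\qquad\beta=\frac{\dot f}f,\qquad S=(q-1)a+2\beta-lb .
$$
By the warped product formulas, the weighted Ricci tensor of (\ref{model}) is diagonal. Its eigenvalues in the radial, flat and spherical directions, multiplied by $r^2$, are
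\begin{align*}
E_1&=(q-1)(a-a^2-\dot a)+2(\beta-\beta^2-\dot\beta)-lb(1+b),\\
E_2&=b\,(S-1),\\
E_3&=(q-2)\,\frac{r^2}{w^2}-\dot a-a(S-1).
\end{align*}
For $\rho\ge1$ we have $(a,\beta)=(1,\beta_0)$, and these numbers are positive. We now prescribe $a$ and $\beta$ as smooth functions of $s=-\log r$, which increases as we move inward. Observe that
$$
\frac d{ds}\log\frac rw=a-1 .
$$

First raise $a$ slowly from $1$ to $1+\eta$, and then hold it there for a time $T$. Since $r/w$ does not decrease, all $E_i$ stay positive if $\eta$ and the speed are small. We take $(q-1)\eta<\frac14$.

Next raise $\beta$ from $\beta_0$ to $\frac34$. After that, lower $a$ from $1+\eta$ to $-\eta$. During these two moves
$$
a-a^2\ge-\eta(1+\eta),\qquad\beta-\beta^2\ge\beta_0-\beta_0^2 .
$$
So, apart from its derivative terms, $E_1$ is at least as large as it was during the hold. It stays positive if the moves are slow enough. During the first move $S\ge q-1-\frac14>1$, and during the second $S\ge\frac32-(q-1)\eta-\frac14>1$. So $E_2>0$.

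The two moves can be fixed independently of $T$. They change $r/w$ by a bounded factor, and $\dot a+a(S-1)$ is bounded along them. The hold multiplies $r/w$ by $e^{\eta T}$. Hence $E_3>0$ throughout if $T$ is large.

Stop at the end of the last move, at $\rho=\rho_*$. The outward normal there is $-\partial_r$, and the principal curvatures are $b/r$ and $\eta/r$. Both are positive. Write $\gamma$ for the resulting metric $dr^2+w^2g_{S^{q-1}}$ on $\{|z|\ge\rho_*\}$.

\medskip
\noindent{\em Step 3. Inserting the neck.}
Let $\eps<\rho_1/3$, let $\gamma_\eps$ and $f_\eps$ be the pullbacks of $\gamma$ and $f$ by $z\mapsto z/\eps$, and put $\varphi_0(y,z)=\varphi(y,0)$. Let $\chi_2$ be a fixed cutoff function of $\rho/\eps$, equal to $0$ near $\rho=\eps$ and to $1$ near $\rho=2\eps$. Define $(g_2,\varphi_2)$ to be $(g_1,\varphi_1)$ outside $\{\rho<2\eps\}$. For $\eps\le\rho\le2\eps$ let
$$
g_2=e^{2u}\big(g_0+\chi_2(g-g_0)\big),\qquad
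\varphi_2=\varphi_0+\chi_2(\varphi-\varphi_0)+\mu u,
$$
and for $\eps\rho_*\le\rho\le\eps$ let
$$
g_2=c^2\rho^{-2\alpha}g_Y+c^2\eps^{2-2\alpha}\gamma_\eps,\qquad
\varphi_2=\varphi_0+\mu\log(c\,\eps^{-\alpha})-2\log f_\eps .
$$
These definitions fit together smoothly.

One more change is needed to keep the old boundary convex. Let $x\ge0$ be a smooth function on $Y$ which vanishes exactly on $\partial Y$ and has $|\nabla x|=1$ there. Let $\chi_3$ be a fixed cutoff function of $\rho/\eps$, equal to $1$ for $\rho\le2\eps$ and to $0$ for $\rho\ge3\eps$. Put
$$
v=\eps^{1/2}e^{-x(y)/\eps}\chi_3,\qquad g_3=e^{2v}g_2 .
$$

Consider a point with $\eps\rho_*\le\rho\le3\eps$. Use normal coordinates for $g_Y$ centered at its $y$-component, and dilate all coordinates by $1/\eps$. Divide the metric by $c^2\eps^{2-2\alpha}$ and subtract a constant from $\varphi_2$. These operations do not affect the sign of the weighted Ricci tensor. In the new coordinates $g_Y$ becomes Euclidean, and $\varphi_0$ constant, up to $O(\eps)$ in $C^2$. The terms containing $\chi_2$ are $O(\eps)$ in $C^2$, and $v$ is $O(\eps^{1/2})$ in $C^2$.

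So the $2$-jet of $(g_3,\varphi_2)$ differs by $O(\eps^{1/2})$ from that of the model with $l=d$, uniformly in the point. On the mirror the same holds with $l=d-1$. The model is fixed and $\rho/\eps$ ranges over the compact interval $[\rho_*,3]$. Hence, for small $\eps$, we have $\Ric^{\varphi_2}(g_3)>0$ on the manifold and on its mirror, and the new face $\{\rho=\eps\rho_*\}$ is strictly convex.

It remains to check the old face $\partial X$ where $\rho\le3\eps$. There are three regions.

\smallskip
If $2\eps\le\rho\le3\eps$, then $g_3=e^{2(u+v)}g$. For the $g$-normal we have $\partial_\nu\rho=O(\eps)$, so
\begin{equation}\label{dv}
\partial_\nu v=\eps^{-1/2}\chi_3\,(1+O(\eps))+O(\eps^{1/2}).
\end{equation}
The numbers $\kappa+\partial_\nu u$ have a positive lower bound by Step 1, so the face stays strictly convex.

If $\eps\le\rho\le2\eps$, the metric $g_0+\chi_2(g-g_0)$ is bounded in $C^1$ independently of $\eps$, and differs from $g_0$ by $O(\eps)$. With respect to it, the principal curvatures and $\partial_\nu u$ are bounded, and (\ref{dv}) holds with $\chi_3=1$. So $\partial_\nu v$ dominates.

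If $\rho\le\eps$, the principal curvatures for $g_2$ are $0$ and those of $\partial Y\subset Y$ divided by $c\rho^{-\alpha}$. Here $\partial_\nu v=\eps^{-1/2}/(c\rho^{-\alpha})$, which again dominates.

\smallskip
Finally we round the corner where the two faces meet transversally. Near it, let $s_1,s_2$ be the signed distances to the faces, negative inside, computed in a slight extension of $g_3$. For large $\Lambda$ the functions $F_i=e^{\Lambda s_i}-1$ have positive definite Hessians near the corner. Let ${\cal M}$ be a regularized maximum. It is smooth and convex, has nonnegative partial derivatives with sum $1$, and equals the maximum away from a thin neighborhood of the diagonal. Then ${\cal M}(F_1,F_2)$ has positive definite Hessian and nonzero gradient. Its zero set is the required strictly convex rounding.
\qed

\bigskip
\noindent{\bf Proof of Proposition~\ref{Close}:}
Let $f=e^{-\varphi/2}$ and let $\lambda>0$ be small. On $X\times S^2$ use the metric $g+\lambda^2f^2g_{S^2}$. Its Ricci tensor is $\Ric^\varphi$ on $TX$, has no mixed terms, and is $(\lambda f)^{-2}+O(1)$ on the fibers. So it is positive. The second fundamental form of the boundary is $\II_{\partial X}>0$ along $\partial X$, is $O(1)$ along $S^2$, and has no mixed terms.

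Identify $D^3$ with the ball $\{s\le\pi/4\}$ in the unit sphere $S^3$, where $s$ is the distance from a pole. On $\partial X\times D^3$ use
$$
e^{2u}\big(g_{\partial X}+2\lambda^2f^2g_{S^3}\big),\qquad u=\lambda^{3/2}\big(\cos s-\cos\tfrac\pi4\big).
$$
The two boundaries are isometric. For the warped product in parentheses, the Ricci tensor is $O(1)$ on the base and $(\lambda f)^{-2}+O(1)$ on the fibers, with no mixed terms. In that metric
$$
-\Delta u=\frac{3\cos s}{2f^2}\,\lambda^{-1/2},\qquad|du|=O(\lambda^{1/2}).
$$
Moreover $\Hess u$ vanishes on the base, has mixed terms $O(\lambda^{1/2})$, and is $O(\lambda^{-1/2})$ on the fibers. By (\ref{conf}), this piece has $\Ric>0$ for small $\lambda$.

Its boundary has principal curvatures $O(\lambda^{1/2})$ along $\partial X$ and $(\sqrt2\lambda f)^{-1}+O(\lambda^{1/2})$ along $S^2$. So the sum of the two second fundamental forms is positive for small $\lambda$. The mirror consists of $X_0\times S^2$ and $\partial X_0\times D^3$, with metrics given by the same formulas, so these pieces also have $\Ric>0$. Proposition~\ref{Glue} now proves the first assertion.

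The half $W^n$ has totally geodesic boundary $(\Sigma,g_\Sigma)$. Make a conformal change $e^{2u}$ with $u$ small in $C^2$, $u=0$ on $\Sigma$, and $\partial_\nu u>0$. This keeps $\Ric>0$ and keeps $g_\Sigma$, and it makes the boundary strictly convex. On $[0,\infty)\times\Sigma$ take
$$
dr^2+w^2g_\Sigma,\qquad w=1+\sigma(1-e^{-r})+\sigma'r,\qquad\sigma>0,\quad0\le\sigma'\le\sigma .
$$
The radial Ricci curvature is $-(n-1)w''/w>0$. The tangential part of the Ricci tensor is
$$
\Ric_\Sigma-\big(ww''+(n-2)w'^2\big)g_\Sigma\ \ge\ \Ric_\Sigma-4(n-2)\sigma^2g_\Sigma .
$$
The principal curvatures at $r=0$ are at least $-2\sigma$. For small $\sigma$, Proposition~\ref{Glue} attaches this end to $W$. The result is complete and diffeomorphic to the interior of $W$. Its volume growth is linear if $\sigma'=0$ and Euclidean if $\sigma'>0$.
\qed

\bigskip
\noindent{\bf Proof of Theorem~\ref{B}:}
By [KaWi, Thm 1] and rescaling, there are $\eps=\eps(n)\in(0,1)$ and $C_1=C_1(n)$ such that, for all $x\in M$ and $R>0$, the image of $\pi_1(B_{\eps R}(x))\to\pi_1(B_R(x))$ has a nilpotent subgroup of index at most $C_1$ with at most $n$ generators. The image is then generated by $n+C_1$ elements.

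Fix $p\in M$ and put $E_R=\{x: d(p,x)>R\}$, so that
$$
H^2_c(M,\FF)=\varinjlim H^2(M,E_R;\FF).
$$
Let $U$ be a finite dimensional subspace of the kernel in the theorem. By the exact sequence of the pair, for large $R$ there is a subspace $V\subset H^1(E_R,\FF)$ which the coboundary maps isomorphically onto $U$.

Let $A=\{3R<d(p,\cdot)<4R\}$. We claim that restriction $V\to H^1(A,\FF)$ is injective. If $\xi\in V$ vanishes on $A$, the Mayer--Vietoris sequence for $M=B_{4R}(p)\cup E_{3R}$ extends $\xi|_{E_{3R}}$ to $M$. Its coboundary in $H^2(M,E_{3R};\FF)$ is then zero, so $\xi=0$.

By Bishop--Gromov comparison, $A$ is covered by $N\le N(n)$ balls $B_i=B_{\eps R/3}(x_i)$ with $x_i\in A$. Note that $B_R(x_i)\subset E_R$. Whenever $B_i$ meets $B_j$, fix a path from $x_i$ to $x_j$ in $B_i\cup B_j\subset B_{\eps R}(x_i)$.

Subdivide a loop in $A$ into arcs, each lying in one of the $B_i$, and join the division points to the centers. This shows that the loop is homologous in $E_R$ to a cycle made of the fixed paths, plus loops lying in the balls $B_{\eps R}(x_i)$. Thus the image of $H_1(A)\to H_1(E_R)$ lies in a subgroup with at most $N^2+N(n+C_1)$ generators. By the claim, this number bounds $\dim V=\dim U$.

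The final inequality follows if $H_2(M,\FF)$ is finite dimensional. Otherwise it holds because both homology groups have countable dimension.
\qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{Cor1}:}
We have $G_n=0$ since $\partial W\ne\emptyset$. By [ShSo], $G_{n-1}=0$ and $G_{n-2}$ is torsion free, hence free. Since $H_1(W)=0$, the cokernel of the map (\ref{onto}) is $H_1(\partial W)$. For each prime $p$, the space $H^1(\partial W,\ZZ_p)$ is the kernel of $H^2(W,\partial W;\ZZ_p)\to H^2(W,\ZZ_p)$. It has dimension at most $C(n)$ by Theorem~\ref{B}. So the finitely generated group $H_1(\partial W)$ is generated by $C(n)$ elements.
\qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{Cor2}:}
We may assume that $P$ is a simplicial complex. It embeds in $S^{n-3}$ since $n-3\ge2d+1$, and $d\le n-6$. Apply Theorem~\ref{C} with $K=L=P$. By Proposition~\ref{Hom}, $P$ is a homotopy retract of $\Sigma$. The retraction $W\to P$ is a homology isomorphism of simply connected spaces, hence a homotopy equivalence. Finally, $\Sigma$ is the boundary of a regular neighborhood of $P$ in $S^n$, so general position gives $\pi_j(\Sigma)\cong\pi_j(P)$ for $j\le n-d-2$.
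\qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{Cor3}:}
Let $G_j$ be the homology groups of $N\#N$, or of $N$ when $k\equiv2\pmod4$. If $k=2l$, the rank of $G_l$ is even, and we let $G'$ be free of half that rank. If $k=2l+1$, then $\Tor G_l\cong T\oplus T$ for some $T$, and we let $G'=(G_l/\Tor G_l)\oplus T$. Put
$$
L=P(G_2,2)\vee\dots\vee P(G_{l-1},l-1)\vee P(G',l).
$$
Since $k\ge10$, we have $\dim L\le k-5$, and $L$ embeds in $S^{k-2}$ as in the proof of Proposition~\ref{Alg}. Apply Theorem~\ref{C} with $n=k+1$ and $K=L$. The closed simply connected $k$-manifold $\Sigma$ has $\Ric>0$, and
$$
H_j(\Sigma)\cong H_j(L)\oplus H^{k-j}(L).
$$
For $j\le l$ this group is $G_j$; when $k=2l$ we use here that $\Tor G_l\cong\Tor G_{l-1}$. The remaining degrees then agree by Poincar\'e duality.
\qed

\begin{thebibliography}{ShYa2}

\bibitem[BoGa]{BoGa} C. Boyer and K. Galicki, Rational homology 5-spheres with positive Ricci curvature, Math. Res. Lett. 9 (2002).

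\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, Fundamental groups and the Milnor conjecture, Ann. of Math. 201 (2025).

\bibitem[Bu]{Bu} B. Burdick, Ricci-positive metrics on connected sums of products with arbitrarily many spheres, arXiv:1811.11906.

\bibitem[CMT]{CMT} G. Carron, I. Mondello and D. Tewodrose, Kato meets Bakry--\'Emery, preprint (2023).

\bibitem[HNW]{HNW} E. Hupp, A. Naber and K.-H. Wang, Lower Ricci curvature and nonexistence of manifold structure, Geom. Topol. 29 (2025).

\bibitem[ItKo]{ItKo} Y. Itokawa and R. Kobayashi, Minimizing currents in open manifolds and the $n-1$ homology of nonnegatively Ricci curved manifolds, Amer. J. Math. 121 (1999).

\bibitem[KaWi]{KaWi} V. Kapovitch and B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.

\bibitem[Lo]{Lo} J. Lott, Some geometric properties of the Bakry--\'Emery--Ricci tensor, Comment. Math. Helv. 78 (2003).

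\bibitem[Pe]{Pe} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in Comparison Geometry, MSRI Publ. 30 (1997).

\bibitem[Re]{Re} P. Reiser, Generalized surgery on Riemannian manifolds of positive Ricci curvature, Trans. Amer. Math. Soc. 376 (2023).

\bibitem[ReTr]{ReTr} P. Reiser and F. Tripaldi, Surgery and positive Bakry--\'Emery Ricci curvature, preprint (2024).

\bibitem[ReWr]{ReWr} P. Reiser and D. Wraith, A generalization of the Perelman gluing theorem and applications, arXiv:2308.06996.

\bibitem[ShYa1]{ShYa1} J.-P. Sha and D.-G. Yang, Examples of manifolds of positive Ricci curvature, J. Differential Geom. 29 (1989).

\bibitem[ShYa2]{ShYa2} J.-P. Sha and D.-G. Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, J. Differential Geom. 33 (1991).

\bibitem[Sh]{Sh} Z. Shen, On complete manifolds of nonnegative $k$th-Ricci curvature, Trans. Amer. Math. Soc. 338 (1993).

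\bibitem[ShSo]{ShSo} Z. Shen and C. Sormani, The codimension one homology of a complete manifold with nonnegative Ricci curvature, Amer. J. Math. 123 (2001).

\bibitem[Sm]{Sm} S. Smale, On the structure of manifolds, Amer. J. Math. 84 (1962).

\bibitem[Wa]{Wa} C. T. C. Wall, Geometrical connectivity I, J. London Math. Soc. (2) 3 (1971).

\bibitem[Wr]{Wr} D. Wraith, Surgery on Ricci positive manifolds, J. Reine Angew. Math. 501 (1998).

\bibitem[WuYa]{WuYa} N. Wu and Z. Yan, Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups, arXiv:2608.15505.

\bibitem[Yau]{Yau} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, Indiana Univ. Math. J. 25 (1976).

\end{thebibliography}

\end{document}
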